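\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Well-posedness and blow-up for Boltzmann]{Critical well-posedness and large data blow-up for a Boltzmann equation via optical depth estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

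\begin{abstract}
We study the planar Boltzmann equation with constant collision kernel in the critical space $L^2_{x,v}$. Small non-negative data give unique global scattering solutions, with no regularity assumption, if $\jb v^sf_0\in L^2$ for some $s>\frac12$ or $f_0\in L^p$ for some $p<\frac32$. Existence fails at both endpoints. Large data in these classes give unique local solutions, and smallness cannot be removed from the global result: we construct a smooth bounded datum of finite mass and energy whose solution blows up in finite time. The proofs use a bilinear bound for the line integrals of the density created by the gain term. The blow-up mechanism is evaporative cooling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background.}
We consider a density $f(t,x,v)\ge0$, with $z=(x,v)\in\R^2\times\R^2$, which solves
\begin{equation}\label{B}
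\D f=Q(f,f)=Q^+(f,f)-f\rho_f,\qquad f(0)=f_0 .
\end{equation}
Here $\D=\partial_t+v\cdot\nabla_x$, $\rho_f=\int f\,dv$, and
\[
Q^+(f,g)(v)=\frac1{2\pi}\int_{\mathbb S^1}\int_{\R^2}
f\big(v-(\omega\cdot(v-u))\omega\big)\,g\big(u+(\omega\cdot(v-u))\omega\big)\,du\,d\omega .
\]
The factor $1/2\pi$ can be removed by rescaling the amplitude. We write $\|\cdot\|_p$ for the norm of $L^p(\R^4)$. Both scaling symmetries of \eqref{B} preserve $\|f_0\|_2$.

Chen, Denlinger and Pavlovi\'c \cite{CDP1}, building on \cite{Ar,KS}, proved global well-posedness and scattering when $\|f_0\|_2$ is small and
\begin{equation}\label{old}
\jb v^{\frac12+}\jb{\nabla_x}^{\frac12+}f_0\in L^2 .
\end{equation}
In \cite{CDP2} they constructed local solutions for large $L^2$ data with finite mass and second moments, but left uniqueness open at that regularity. The obstacle is the loss term, which is known to destroy uniform continuity of the solution map at low Sobolev regularity \cite{CH,CSZ}. He and Jiang \cite{HJ} replaced derivatives by a second Lebesgue norm for soft potentials in three dimensions, and noted that their method does not cover the plane.

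Large data have global renormalized solutions \cite{DL}. Blow-up is known for the equation without loss term \cite{ACI}. For the full cutoff equation it was recently obtained from Euler implosions, in three dimensions and for kernels $|v-u|^\gamma$ with $\sqrt3<\gamma\le2$ \cite{JSWZZ}. We know of no earlier example of blow-up from bounded data of finite mass for a Maxwellian kernel.

\subsection{Summary of the present work.}
The main theorem of \cite{CDP1} assumes derivatives, a velocity weight, and smallness. We show that the derivatives can be dropped, that the exponent of the weight is optimal, and that smallness is necessary.

The \emph{optical depth} of a free trajectory is the integral of the spatial density along it. For a free $L^2$ solution it can be infinite. Our main estimate, Proposition \ref{depth}, says that particles which have collided at least once contribute a \emph{bounded} optical depth. Thus we only need a hypothesis on the free density.

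To produce blow-up we remove the fastest particles from a cloud and let the rest return to equilibrium. This is evaporative cooling \cite{He}, and it increases the critical norm. The core of the cloud then dominates a smaller copy of the original, and the process can be repeated; compare the self-replicating scheme of Tao \cite{Ta}. Particles are removed by fast beams, which are part of the initial datum and are small in $L^2$. That fast beams can deplete a slow population is the mechanism of Chen and Holmer \cite{CH}. We show that they can be arranged to remove an essentially arbitrary part of it.

\subsection{Main results.}
Put
\[
\T F(t,x,v)=F(x-tv,v),\quad \rho[F]=\rho_{\T F},\quad
f^\#(t,z)=f(t,x+tv,v),\quad f^*_T=\sup_{0\le t<T}|f^\#(t)| .
\]
We omit $T$ when it is clear. A \emph{solution} on $[0,T]$ is a function $f\ge0$ such that $f_T^*\in L^2$, $\rho_f\in L^1_{\rm loc}([0,T]\times\R^2)$, and $f^\#(t)=f_0+\int_0^tQ(f,f)^\#$ for a.e.\ $z$. This integral converges absolutely by Lemma \ref{bil} and Fubini's theorem, and $f\in C([0,T];L^2)$. The condition $f^*_T\in L^2$ follows from $Q^+(f,f)\in L^1_tL^2_z$, so the solutions of \cite{CDP1} are included. A solution on $[0,T)$ is a solution on each $[0,T']$ with $T'<T$.

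\begin{theorem}\label{main}
Let $0\le f_0\in L^2$, and assume that
\begin{equation}\label{H}
\rho[f_0]\in L^2_{t,x}+L^1_tL^\infty_x\quad\text{on }[0,T]\times\R^2\text{ for every }T<\infty .
\end{equation}
This holds if $f_0\in\mathcal X$, where $\mathcal X=\jb v^{-s}L^2$ with $s>\frac12$, or $\mathcal X=L^2\cap L^p$ with $1\le p<\frac32$.
\begin{enumerate}
\item[(i)] Equation \eqref{B} has a unique maximal solution, defined on $[0,T_{\max})$ with $T_{\max}>0$. If $T_{\max}<\infty$, then $f^*_{T_{\max}}\notin L^2$.
\item[(ii)] If $\|f_0\|_2\le\eta_0$, where $\eta_0>0$ is an absolute constant, then $T_{\max}=\infty$, the limit $\lim_{t\to\infty}f^\#(t)$ exists in $L^2$, and
\[
\|f^*_\infty\|_2^2+\|Q^+(f,f)\|_{L^1_{t\ge0}L^2_z}\le C\|f_0\|_2^2 .
\]
\item[(iii)] If $0\le f_0^n\to f_0$ in $\mathcal X$ and $T<T_{\max}$, then the solutions $f^n$ exist on $[0,T]$ for large $n$, and $\|(f^n-f)^*_T\|_2\to0$.
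\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
For every $\eta>0$ there is a smooth bounded $f_0\ge0$ with
$\|\jb v^{1/2}f_0\|_2+\|f_0\|_{3/2}<\eta$
for which \eqref{B} has no solution on any interval $[0,T]$, $T>0$.
\end{theorem}

\begin{remark}
Theorem \ref{main} covers every non-negative $L^2$ datum of finite mass. By Theorem \ref{sharp}, the ranges of $s$ and $p$ are optimal and \eqref{H} cannot be omitted. We do not claim that \eqref{H} is necessary for an individual datum, nor that uniqueness holds among all renormalized solutions.
\end{remark}

\subsection{The blow-up theorem.}

\begin{theorem}\label{blow}
Let $m\ge2$.
\begin{enumerate}
\item[(i)] There is $0\le f_0\in C^\infty\cap L^\infty$, with $\jb z^mf_0\in L^1$, for which $T_{\max}=1$. The solution is bounded on $[0,T]\times\R^4$ for each $T<1$, it has no limit in $L^2$ as $t\to1$, and
\[
\sup_{t<1}\|f(t)\|_2<\infty,\qquad
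\limsup_{t\to1}\|f(t)\|_p=\infty\quad(2<p\le\infty).
\]
\item[(ii)] There is $0\le f_0\in C^\infty\cap L^\infty$, with $\jb z^mf_0\in L^1$ and bounded velocity support, which satisfies \eqref{old} and whose solution is global but does not scatter in $L^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
These data have finer and finer structure at infinity. The construction does not give Schwartz data, for which the question of blow-up remains open.
\end{remark}

\section{Technical preliminary: Collisions and Strichartz estimates}

In this section we collect standard tools. For a time interval $I$, define
\[
X_I\mu(z)=\int_I\mu(t,x+tv)\,dt,\qquad \N_IF=X_I\rho[F],\qquad
\Gamma_I(F,G)=\int_IQ^+(\T F,\T G)^\#\,dt .
\]
We omit $I$ when $I=\R$. The arguments of these operators are always non-negative. We often use that $\D w+\mu w=S$, with $\mu\ge0$, implies
\begin{equation}\label{duh}
|w^\#(t)|+\int_{t_0}^t(\mu|w|)^\#\le|w^\#(t_0)|+\int_{t_0}^t|S|^\# .
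\end{equation}
For a solution $f$ we write $\nu(t)=X_{[0,t]}\rho_f$.

Setting $u-v=a\omega+b\omega^\perp$ gives the Carleman formulas
\begin{equation}\label{carl}
\begin{aligned}
Q^+(f,g)(v)&=\frac1{2\pi}\int_{\mathbb S^1}d\omega\int_\R f(v+a\omega)\,da\int_\R g(v+b\omega^\perp)\,db\\
&=\frac1\pi\int_{\R^2}\int_\R f(v_1)\,g\big(v+\beta(v_1-v)^\perp\big)\,d\beta\,dv_1 .
\end{aligned}
\end{equation}
In particular $Q^+$ is symmetric. Since $(\int\varphi\,da)^2\le4\sup\varphi\int|a|\varphi\,da$ for $\varphi\ge0$, Cauchy--Schwarz in $\omega$ gives
\begin{equation}\label{sup}
|Q^+(f,g)|^2\le C\|f\|_{L^\infty_v}\|f\|_{L^1_v}\|g\|_{L^\infty_v}\|g\|_{L^1_v}.
\end{equation}
In complex notation, the weak form is
\begin{equation}\label{weak}
\int Q^+(f,g)h\,dv=\int_0^{2\pi}\frac{d\vartheta}{2\pi}\iint f(v_1)g(v_2)h(v')\,dv_1dv_2,
\end{equation}
where $v'=\zeta v_1+(1-\zeta)v_2$ and $\zeta=(1+e^{i\vartheta})/2$. For a collision at $(t,x)$ put $z_i=(x-tv_i,v_i)$ and $z'=(x-tv',v')$. As $|x-tv|^2+|v|^2$ is a collision invariant and $|\zeta|\le1$,
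\begin{equation}\label{labels}
|z'|^2\le|z_1|^2+|z_2|^2,\qquad |z'|\le|z_2|+\jb t|v_1-v_2| .
\end{equation}

We quote three results.
\begin{enumerate}
\item[(A)] \cite{CP,KT} If $1\le p\le r$, $\frac1q=\frac1p-\frac1r$, $\frac2a=\frac1p+\frac1r$ and $q>a$, then $\|\T F\|_{L^q_tL^r_xL^p_v}\le C\|F\|_a$.
\item[(B)] \cite[Proposition 5.4, Lemma 6.1]{CDP1} One has $\|Q^+(\T F,\T G)\|_{L^1_tL^2_z}\le C\|F\|_2\|G\|_2$, and $\|\rho[F]\|_{L^2_tL^4_x}\le C_s\|\jb v^sF\|_2$ for $s>\frac12$.
\item[(C)] \cite{GLPS}, \cite[Lemma 4.1]{Ar} If $u_n$ is bounded in $L^2_{\rm loc}$ and $\D u_n$ in $L^1_{\rm loc}$, then $\int u_n\psi(v)\,dv$ is precompact in $L^1_{\rm loc}$ for each $\psi\in C_c^\infty$.
\end{enumerate}
By (A), for $\frac43\le p<\infty$,
\[
[F]_{p,I}:=\|\T F\|_{L^{3p/2}(I\times\R^2;\,L_v^{3p/4})}\le C\|F\|_p .
\]
For fixed $F\in L^p$, $[F]_{p,I}\to0$ as $|I|\to0$. The case $p=\frac43$ and its dual read
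\begin{equation}\label{xray}
\|\rho[F]\|_{L^2_{t,x}}\le C\|F\|_{4/3},\qquad \|X\mu\|_4\le C\|\mu\|_{L^2_{t,x}} .
\end{equation}
The first estimate below is of the type used in \cite{Ar,HJ}.

\begin{lemma}\label{bil}
For $\frac43\le p\le\frac52$,
\[
\|\Gamma_I(F,G)\|_p\le C[F]_{2,I}[G]_{p,I},\qquad
\|F\,X_I\mu\|_{4/3}\le C[F]_{2,I}\|\mu\|_{L^2(I\times\R^2)} .
\]
\end{lemma}

\begin{proof}
Take $(p_1,p_2,p_3)=(\frac32,\frac{3p}4,\frac{3p'}4)$. By Young's inequality, the inner integral in \eqref{weak} is at most
$|\zeta|^{-2/p_1'}|1-\zeta|^{-2/p_2'}\|f\|_{L^{p_1}_v}\|g\|_{L^{p_2}_v}\|h\|_{L^{p_3}_v}$.
The prefactor is integrable because $p_1,p_2<2$. H\"older's inequality in $(t,x)$ now gives
$\int\Gamma_I(F,G)H\le C[F]_{2,I}[G]_{p,I}[H]_{p',I}$.
Similarly, $\int FH\,X_I\mu=\int_I\int\mu\,\rho[FH]\le\|\mu\|_{L^2}[F]_{2,I}[H]_{4,I}$. Both claims follow by duality.
\end{proof}

\section{The optical depth of the gain term}

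The unweighted estimate below is used throughout. The weighted ones are needed only for blow-up.

\begin{proposition}\label{depth}
We have
\begin{equation}\label{NG}
\|\N\Gamma(F,G)\|_\infty\le C\|F\|_2\|G\|_2 .
\end{equation}
If $I\subset[0,\tau]$, $0\le\gamma\le\frac1{25}$ and $P=\Gamma_I(F,G)$, then
\begin{equation}\label{NGw}
\|\N(\jb z^\gamma P)\|_\infty+\|\jb v^\gamma\N P\|_\infty+\|\jb z^\gamma P\|_2
\le C_\tau\|F\|_2\|\jb z^\gamma G\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The $L^\infty$ bounds.} We have
$\N\Gamma(F,G)(0)=\int Q^+(\T F,\T G)(t,(t-s)v,v)\,dt\,ds\,dv$.
Put $x=(t-s)v$ and $\mu=1/(t-s)$, so that $ds\,dv=d\mu\,dx$. By \eqref{carl},
\[
\N\Gamma(F,G)(0)=\int F(z_1)G(z_2)\,d\mathsf m,\qquad d\mathsf m=\tfrac1\pi\,dz_1\,dt\,d\mu\,d\beta,
\]
where $x=x_1+tv_1$, $v_2=\mu x+\beta(v_1-\mu x)^\perp$ and $z_2=(x-tv_2,v_2)$. The induced measure on pairs $(z_1,z_2)$ is symmetric, because $\Gamma$ is. For $v_\circ\in\R^2$ let
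\[
\phi(z)=|x\wedge v|^{-1/2}|v|^{-1},\qquad
\Omega=\Big(1+\frac{|v_1|+|v_2|}{|v_2-v_\circ|}\Big)^\gamma .
\]
We claim that, uniformly in $v_\circ$ and in $z_1$ with $x_1\wedge v_1\ne0$,
\begin{equation}\label{schur}
\int\frac{\phi(z_2)}{\phi(z_1)}\,\Omega^2\,dt\,d\mu\,d\beta\le C .
\end{equation}
The claim is invariant under time translations, $O(2)$, and separate dilations of $x$ and $v$. So we may take $v_1=(1,0)$ and $x=(t,-1)$. Write $\mu=(t-\alpha)/\jb t^2$ and $s=\alpha+\beta$. Then
\[
x\cdot v_2=t-s,\qquad x\wedge v_2=\alpha\beta,\qquad
\jb t|v_2|=\big((t-s)^2+\alpha^2\beta^2\big)^{1/2}\ge|t-s|^{3/4}|\alpha\beta|^{1/4}.
\]
Also $\jb t|v_2-v_\circ|\ge|s-s_\circ|$, where $s_\circ=t-x\cdot v_\circ$. Hence the integral in \eqref{schur} is at most
\[
C\int\jb t^{-1}|\alpha\beta|^{-3/4}|t-s|^{-3/4}\big(\jb t\jb\alpha\jb\beta\big)^{2\gamma}
\big(1+|s-s_\circ|^{-2\gamma}\one_{|s-s_\circ|<1}\big)\,d\alpha\,ds\,dt .
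\]
At fixed $s$, the factors containing $\alpha,\beta$ integrate to at most $C|s|^{-1/2}\jb s^{4\gamma}$. The function $s\mapsto|s|^{-1/2}\jb s^{4\gamma}|t-s|^{-3/4}$ has $L^1$ norm at most $C|t|^{-1/4}\jb t^{4\gamma}$ and $L^{5/4}$ norm at most $C|t|^{-9/20}\jb t^{4\gamma}$. Since $10\gamma<1$, H\"older's inequality leaves
$C\int\jb t^{6\gamma-1}(|t|^{-1/4}+|t|^{-9/20})\,dt$.
This is finite because $6\gamma<\frac14$, which proves \eqref{schur}.

By Cauchy--Schwarz, symmetry and \eqref{schur},
\[
\int F(z_1)G(z_2)\Omega\,d\mathsf m\le
\Big(\int F(z_1)^2\frac{\phi(z_2)}{\phi(z_1)}\Omega^2d\mathsf m\Big)^{\frac12}
\Big(\int G(z_2)^2\frac{\phi(z_1)}{\phi(z_2)}d\mathsf m\Big)^{\frac12}\le C\|F\|_2\|G\|_2 .
\]
Both $\N$ and $\Gamma$ commute with translations of $z$, so \eqref{NG} follows. To evaluate the weighted quantities at $z_0=(x_0,v_0)$, translate $z_0$ to $0$ and take $v_\circ=-v_0$. In the original variables $\Omega=(1+(|v_1-v_0|+|v_2-v_0|)/|v_2|)^\gamma$. Then \eqref{labels} gives $\jb{z'}^\gamma+\jb{v_0}^\gamma\le C_\tau\jb{z_2}^\gamma\Omega$. This bounds the first two terms of \eqref{NGw}.

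\emph{Step 2: The weighted $L^2$ bound.} Let $F_N,G_M$ be the restrictions to $|v|\sim N$ and $|v|\sim M$, with $N,M\in2^{\mathbb Z}$. In a collision between them, $\jb{z'}\le C_\tau\jb{z_2}(1+N/M)$. Lemma \ref{bil} controls the whole region $N\le8M$. For $N>8M$ it suffices to show
\begin{equation}\label{off}
\|\Gamma(F_N,G_M)\|_2\le C(M/N)^{1/2}\|F_N\|_2\|G_M\|_2,
\end{equation}
since one can then sum by Young's inequality on $\mathbb Z$.

Put $\bar F(v)=\|F(\cdot,v)\|_{L^2_x}$. The Loomis--Whitney inequality in $\R^3$, for the directions $(1,v_1)$, $(1,v_2)$, $(1,v')$, gives
\[
\int F(z_1)G(z_2)H(z')\,dt\,dx\le\frac{\bar F(v_1)\bar G(v_2)\bar H(v')}{|(v_1-v')\wedge(v_2-v')|^{1/2}}
=\frac{\bar F(v_1)\bar G(v_2)\bar H(v')}{|\zeta(1-\zeta)|^{1/2}|v_1-v_2|}.
\]
Normalize $F_N,G_M,H$ in $L^2$, and apply Cauchy--Schwarz either in $v_1$ or in $v_2$. We obtain
\[
\int\Gamma(F_N,G_M)H\le\frac CN\int_0^{2\pi}\min\Big(\frac M{|\zeta|},\frac N{|1-\zeta|}\Big)\frac{d\vartheta}{|\zeta(1-\zeta)|^{1/2}}\le C\Big(\frac MN\Big)^{1/2},
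\]
which is \eqref{off}.
\end{proof}

\section{Existence, uniqueness and scattering}

We now prove Theorem \ref{main}. As in \cite{CDP1}, the gain term provides an upper barrier. As in \cite{HJ}, differences are estimated using a smaller Lebesgue exponent.

\subsection{A contraction estimate.}
For $\mu\ge0$ let
\[
\|\mu\|_{M(I)}=\inf\big\{\|\mu_1\|_{L^2(I\times\R^2)}+\|X_I\mu_2\|_\infty:\ \mu=\mu_1+\mu_2,\ \mu_i\ge0\big\}.
\]
Call $0\le F\in L^2$ \emph{admissible} if $\|\rho[F]\|_{M(I)}\to0$ as $|I|\to0$, uniformly for $I$ in bounded subsets of $[0,\infty)$. Sums and non-negative minorants of admissible functions are admissible, and \eqref{H} implies admissibility.

Moreover, $\Gamma(F,G)$ is admissible for all $F,G\in L^2$. Indeed, write $G=G'+G''$ with $G'\in L^{4/3}$ and $\|G''\|_2$ small. Then $\rho[\Gamma(F,G')]\in L^2_{t,x}$ by Lemma \ref{bil} and \eqref{xray}, while $\N\Gamma(F,G'')$ is uniformly small by \eqref{NG}.

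\begin{lemma}\label{contr}
Let $G$ be admissible, and put $\cK_IW=2\Gamma_I(G,W)+G\,\N_IW$. If $I\subset[0,T]$ is short enough, depending on $G$ and $T$, then $\sum_n\cK_I^nG<\infty$ a.e.
\end{lemma}

\begin{proof}
Let $\mathsf a(W)=\|W\|_{L^{4/3}+L^2}$ and $\mathsf b(W)=\|\rho[W]\|_{M(I)}$. By \eqref{xray}, $\mathsf b(W)\le C\|W\|_{4/3}$. Below, $o(1)$ refers to $|I|\to0$.

Lemma \ref{bil} shows that $\Gamma_I(G,\cdot)$ has norm $o(1)$ on $L^{4/3}$ and on $L^2$. With $G=G'+G''$ as above,
$\mathsf b(\Gamma_I(G,W))\le C([G']_{4/3,I}+\|G''\|_2)\|W\|_2$.
Hence $(\mathsf a+\mathsf b)(\Gamma_I(G,W))\le o(1)\mathsf a(W)$.

Next let $\rho[W]=\mu_1+\mu_2$. Then $\|GX_I\mu_1\|_{4/3}\le o(1)\|\mu_1\|_{L^2}$ by Lemma \ref{bil}. Also $GX_I\mu_2\le\|X_I\mu_2\|_\infty G$, and $\mathsf b(G)=o(1)$. Altogether,
\[
\mathsf a(\cK_IW)\le o(1)\mathsf a(W)+C\|G\|_2\,\mathsf b(W),\qquad
\mathsf b(\cK_IW)\le o(1)(\mathsf a+\mathsf b)(W).
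\]
So for short $I$ the operator $\cK_I$ at least halves $\mathsf a+(1+4C\|G\|_2)\mathsf b$, which is finite at $G$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
\emph{The spaces $\mathcal X$.} Let $f_0\in\mathcal X$. In the Lebesgue case we may assume $p\ge\frac43$, by interpolation. By (A) or (B), $\rho=\rho[f_0]$ lies in $L^{r'}_tL^r_x$ on bounded time intervals for some $2\le r<\infty$. Put $\lambda(t)=\|\rho(t)\|_{L^r}^{r'}\in L^1_t$. Then $\int_{\rho>\lambda}\rho^2dx\le\lambda$, so \eqref{H} holds.

\emph{Uniqueness.} Two solutions $f,g$ on $[0,T]$ with admissible data satisfy $f^\#,g^\#\le G$, where $G=f_0+g_0+\Gamma(f^*,f^*)+\Gamma(g^*,g^*)$ is admissible. Their difference solves $\D w+\rho_fw=Q^+(f+g,w)-g\rho_w$. On a short interval $I=[t_0,t_1]$, \eqref{duh} shows that $W=\sup_I|w^\#|\le G$ satisfies $W\le|w^\#(t_0)|+\cK_IW$. By Lemma \ref{contr},
\begin{equation}\label{diff}
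W\le\sum_{n\ge0}\cK_I^n|w^\#(t_0)| .
\end{equation}
Uniqueness follows by subdividing $[0,T]$.

\emph{A barrier.} Suppose that $0\le F\in L^2$ and $[F]_{2,J}\le\eta_1$, a small absolute constant. Put $G_0=F$ and $G_{n+1}=F+\Gamma_J(G_n,G_n)$. By Lemma \ref{bil}, $[G_n]_{2,J}\le2\eta_1$ for all $n$. By the same lemma and \eqref{labels}, the increasing limit $G$ satisfies
\begin{equation}\label{barrier}
G=F+\Gamma_J(G,G),\qquad \|G\|_p\le2\|F\|_p\ \ (p=\tfrac43,2),\qquad\|\jb zG\|_2\le2\|\jb zF\|_2 .
\end{equation}
We call $G$ the barrier of $F$ on $J$. It is admissible if $F$ is.

\emph{Existence.} Let $F$ be admissible as well, and let $t_0$ be the left endpoint of $J$. Starting from $f_{(0)}=0$, solve
\[
\D f_{(n+1)}+\rho_{f_{(n)}}f_{(n+1)}=Q^+(f_{(n)},f_{(n)}),\qquad f_{(n+1)}^\#(t_0)=F .
\]
Inductively $0\le f_{(n)}^\#(t)\le F+\Gamma_{[t_0,t]}(G,G)\le G$. On a short interval $I$ starting at $t_0$, \eqref{duh} gives $|f_{(n+1)}^\#-f_{(n)}^\#|\le\cK_I^nG$. By Lemma \ref{contr} and dominated convergence, the iterates converge to a solution. The same upper bound persists on consecutive short intervals, so the solution exists on $J$ and $f^\#\le G$.

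This gives local existence. If $T_{\max}<\infty$ and $f^*=f^*_{T_{\max}}\in L^2$, then each $f^\#(t_0)\le f_0+\Gamma(f^*,f^*)$ is admissible, and $[f^\#(t_0)]_{2,J}\le[f^*]_{2,J}\le\eta_1$ on intervals of a fixed length. The solution would then extend, so (i) is proved.

\emph{Small data.} Take $J=[0,\infty)$. The bound in (ii) follows from \eqref{barrier} and (B). By \eqref{duh}, $\int_0^\infty(f\rho_f)^\#\le G$. So $f^\#(t)$ converges a.e.\ as $t\to\infty$, and hence in $L^2$.

\emph{Continuity.} It suffices to treat a subsequence with $\sum_n\|f_0^n-f_0\|_{\mathcal X}<\infty$. Then $F_k=\sup_{n\ge k}f_0^n$ is admissible and decreases to $f_0$. Divide $[0,T]$ into intervals $J$ with $[f_T^*]_{2,J}\le\eta_1/2$. For large $k$, the barrier of $F_k$ on the first interval dominates $f^\#$ and all $(f^n)^\#$, $n\ge k$. By \eqref{diff} and dominated convergence, $\sup_J|(f^n-f)^\#|\to0$ a.e.\ and in $L^2$. At the right endpoint we again have a.e.\ convergence under an admissible majorant, so the argument can be repeated. \qed

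\subsection{Propagation of bounds.}
\begin{lemma}\label{prop}
Suppose $f_0\ge0$ is bounded, has bounded velocity support, and $\jb z^2f_0\in L^1$. Then $f_T^*\in L^{4/3}\cap L^\infty$ and $\jb zf_T^*\in L^2$ for $T<T_{\max}$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into intervals $J$ with $[f_T^*]_{2,J}\le\eta_1$. The integral bounds follow from \eqref{barrier} and uniqueness.

If $F,G$ are bounded with compact support, then so is $\Gamma_{[0,T]}(F,G)$. By density and \eqref{NG}, $\|\N_I\Gamma_{[0,T]}(F,G)\|_\infty\to0$ as $|I|\to0$ for all $F,G\in L^2$. Since $\rho[f_0]$ is bounded, the barrier $\tilde G$ of $f_T^*$ on $J$ satisfies $\|\N_I\tilde G\|_\infty\to0$. On $I=[t_0,t_1]\subset J$, the barrier iterates for $F=f^\#(t_0)$ lie below $\tilde G$. So \eqref{sup} gives
$\|G_{n+1}\|_\infty\le\|F\|_\infty+C\|\N_I\tilde G\|_\infty\|G_n\|_\infty$.
Thus $\|f(t)\|_\infty$ at most doubles on each sufficiently short $I$.
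\end{proof}

\section{Fast beams and non-existence}

\subsection{Beams.}
For an open interval $I$, let $\mathcal A(I)$ be the set of non-negative $a\in C_c^\infty(I\times\mathbb S^1\times\R)$. Fix $0\le\beta\in C_c^\infty(1,2)$ with $\int\beta(r)r\,dr=1$. With $\omega=v/|v|$, define
\[
A_N[a](x,v)=\frac1{2\pi N^2}\,\beta\Big(\frac{|v|}N\Big)\,a(t_c,\omega,q),\qquad
t_c=-\frac{x\cdot\omega}{|v|},\quad q=x\cdot\omega^\perp .
\]
The trajectory is $x+tv=q\omega^\perp+(t-t_c)v$, and $dx=|v|\,dt_c\,dq$. The density is
\begin{equation}\label{beam}
\rho[A_N[a]](t,x)=\int\beta(r)r\,dr\int_{\mathbb S^1}a\Big(t-\frac{x\cdot\omega}{Nr},\omega,x\cdot\omega^\perp\Big)\frac{d\omega}{2\pi}.
\end{equation}
For $|x|\ll N$ it is close to
\[
\cB a(t,x):=\int_{\mathbb S^1}a(t,\omega,x\cdot\omega^\perp)\frac{d\omega}{2\pi}.
\]

\begin{lemma}\label{beams}
Let $a\in\mathcal A((0,\tau))$ be supported in $|q|\le R$, where $1\le R\le N$ and $N\ge2$. Then $A=A_N[a]$ satisfies
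\[
A\le\frac C{N^2},\quad|\supp A|\le CRN^3,\quad\rho[A]\le C\min\Big(1,\frac R{|x|}\Big),\quad
\sup_{|v|\ge N}\N A\le\frac{CR\log N}N,
\]
with $C$ depending only on $\tau$ and $\sup a$.
\end{lemma}

\begin{proof}
The first three bounds follow directly from the formulas. The third controls the contribution of $|t|\le2\tau$ to $\N A$. If $|t|>2\tau$, the integrand in \eqref{beam} vanishes unless $|x|\ge N|t|/2$, and for each $\omega$ it confines $r$ to an interval of length $C/|t|$. Hence $\rho[A]\le CR/(Nt^2)$ there.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}.}
Choose a smooth $a=a(t,q)$ which is positive on $(0,1)\times(-1,1)$ and zero elsewhere. The proof of Lemma \ref{beams} applies to it. Let
\[
f_0=\eps\sum_{k\ge1}k^{-1}A_{2^k}[a].
\]
The terms have disjoint supports, and $\|A_N[a]\|_{3/2}+\|\jb v^{1/2}A_N[a]\|_2\le C$. So both norms of $f_0$ are $O(\eps)$. For $0\le t\le1$, $\rho[A_N[a]]$ vanishes when $|x|>3N$. Therefore
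\begin{equation}\label{flux}
\int\T f_0\,\frac{dv}{|v|}\le C\eps\jb x^{-2}.
\end{equation}

Suppose $f$ is a solution on $[0,T]$, with $T\le1$. Let $\mu$ be the spatial density of the unscattered part, whose profile is $e^{-\nu(t)}f_0$. Define $u^\#(t)=\exp(-X_{[0,t]}\mu)f_0$, so that $\D u=-\mu u$. Since $f^\#\le e^{-\nu}f_0+\Gamma(f^*,f^*)$, \eqref{NG} shows that $\nu(t)-X_{[0,t]}\mu$ is non-negative and bounded. Hence $\mu\le\rho_u\le C_f\mu$, and $\rho_u$ is locally integrable. For $R\ge2$ put
\[
Y_R=\int_0^T\!\!\int_{|x|<R}\jb x^{-2}\rho_u<\infty,\qquad S=\int_0^T\!\!\int_{|x|<2}\rho_u<\infty .
\]
Call a trajectory \emph{early} if $t_c+1/|v|\le T$. Such a trajectory spends time at least $1/|v|$ in $\{|x|<2\}$ during $[0,T]$. So whenever $|x+tv|<R$,
\begin{equation}\label{early}
u^\#(t)\le|v|\int_0^T(\one_{|x|<2}u)^\#+\int_0^T(\one_{|x|<R}\,\mu u)^\# .
\end{equation}
Since $\int\jb{x+tv}^{-2}dt\le\pi/|v|$, \eqref{flux} shows that early trajectories contribute at most $\pi S+C\eps Y_R$ to $Y_R$. On the others, $\int_0^T\jb{x+tv}^{-2}dt\le C|v|^{-1}\jb{|v|(t_c-T)}^{-1}$, so they contribute at most $C\sum_k2^{-k}$. The constants $C$ are independent of $f$ and $T$. For small $\eps$ we conclude that $Y_\infty<\infty$.

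Now take $t=0$ and $R=\infty$ in \eqref{early}. This gives $\int_{\rm early}f_0\,dz/|v|\le S+C\eps Y_\infty<\infty$. But each term of $f_0$ with $k$ large contributes at least $c_T\eps/k$ to this integral, a contradiction. \qed

\section{A filter made of beams}

In this section we show that the absorption $\cB a$, which does not depend on $v$, can select particles by position and velocity. The result is a relative of Falconer's theorem on sets with prescribed projections \cite{Fa}, and the sawtooth below is a form of the classical Venetian blind construction. Closures are taken for local convergence in measure.

\begin{proposition}\label{filter}
For any bounded open interval $I$, the closure of $\{X\cB a:a\in\mathcal A(I)\}$ contains every measurable function $\R^4\to[0,\infty)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Arbitrary absorption.} For $d=1,2$, let $\mathcal C_d$ be the closure of $\{X\lambda:0\le\lambda\in C_c^\infty(I\times\R^d)\}$, a convex cone of functions on $\R^{2d}$. By mollification it contains $X\lambda$ for all bounded $\lambda\ge0$ with compact support in $I\times\R^d$. We claim that it contains every non-negative measurable function.

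It suffices to show that $\mathcal C_d$ is preserved under multiplication by indicators of half-spaces in $v$. Indeed, concentrating $\lambda$ near a time $t_0\in I$ then gives $\one_{Q'}(x+t_0v)\one_{Q''}(v)\in\mathcal C_d$ for all boxes $Q',Q''$, and these generate a dense cone.

In this step $x_1,v_1$ denote first coordinates. By orthogonal and Galilean changes of variables, it is enough to prove the following for every $\lambda$ and every $R>0$: there are $\lambda_k$ such that $X\lambda_k\to X\lambda$ on $\{v_1>R\}$ and $X\lambda_k\to0$ on $\{0<v_1<R\}$.

Let $\{\cdot\}$ be the fractional part, $n=k^2$ and $\epsilon=2^{-n}/n$. Put
\[
\varphi(s)=\frac Rn\sum_{i=0}^{n-1}2^{-i}\{2^is\},\qquad
\mathsf h(s,y)=\epsilon^{-1}\one_{\{y-\varphi(s)\}<\epsilon},\qquad
\mathsf H(y,c)=\int_0^1\mathsf h(s,y+cs)\,ds .
\]
The function $\varphi$ has slope $R$ and downward jumps. If $c>R$, then $\varphi(s)-cs$ decreases at rate at least $c-R$, and its range on $[0,1]$ lies in an interval of length $c+2R$. Hence $\mathsf H\le(c+2R+2)/(c-R)$.

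If $0<c<R$, choose $0\le j\le n$ with $|c-jR/n|\le R/n$. On a dyadic interval of length $2^{-j}$, the terms with $i<j$ are affine with total slope $jR/n$, and the others oscillate by at most $2^{1-j}R/n$. So $\varphi(s)-cs$ oscillates there by at most $3\cdot2^{-j}R/n$. Hence $|\{y\in[0,1]:\mathsf H(y,c)>0\}|\le(3R+1)/n$.

Take independent random variables $Y_i$, uniform on $[0,1]$, and set
\[
\lambda_k(t,x)=\lambda(t,x)\,\mathsf h\big(kt,\,kx_1+Y_{\lfloor kt\rfloor}\big).
\]
For fixed $z$, $X\lambda_k(z)$ has mean $X\lambda(z)$. It is a sum of $O(k)$ independent terms, and the $i$th is at most $k^{-1}\sup\lambda\cdot\mathsf H(kx_1+iv_1+Y_i,v_1)$. If $v_1>R$, its variance is $O(1/k)$. If $0<v_1<R$, it is non-zero with probability $O(k/n)=O(1/k)$. By Fubini's theorem, suitable realizations converge locally in measure. This proves the claim.

\emph{Step 2: Absorption by beams.} Let $\mathcal C$ be the closure in the proposition. By Step 1 with $d=1$, the functions $x\mapsto\int\lambda(s,x_1+sx_2)\,ds$ are dense among non-negative measurable functions on $\R^2$. The substitution $\omega^\perp=(1,s)/\jb s$ writes each of them as $\int\tilde a(\omega,x\cdot\omega^\perp)\,d\omega$ with $0\le\tilde a\in C_c^\infty$. Multiply $\tilde a$ by an approximate identity at a time $t_0\in I$. It follows that $\mathcal C$ contains $\psi(x+t_0v)$ for every measurable $\psi\ge0$. By Riemann sums it contains $X\lambda$ for all $0\le\lambda\in C_c^\infty(I\times\R^2)$. Hence $\mathcal C\supset\mathcal C_2$.
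\end{proof}

\section{One cooling step}

Here we turn a cloud into a smaller copy of itself, in a way that tolerates errors. Fix $m\ge2$.

\subsection{The homogeneous profile.}
\begin{lemma}\label{hom}
There are a non-zero radial function $0\le\phi\in C_c^\infty(\R^2)$ and numbers $\sigma>1$, $0<b<\sigma^{-2(m+1)}$, $\tau>0$, $0<c_0<1$ such that the solution of $\partial_t\mathsf F=Q(\mathsf F,\mathsf F)$, $\mathsf F(0)=\phi$, is bounded and
\[
\mathsf F(\tau,v)>e^{2c_0}\sigma^{-1}b^{-2}\phi(v/b)\qquad\text{for }v\in b\supp\phi .
\]
\end{lemma}

\begin{proof}
Let $M_\theta=(2\pi\theta)^{-1}e^{-|v|^2/2\theta}$. The function $M_1\one_{|v|^2<2\eta}$ has mass $\varrho=1-e^{-\eta}$ and temperature $\theta=1-\eta e^{-\eta}/\varrho$. Put $\sigma^{-1}=1-2e^{-\eta}$. For large $\eta$ we have $\varrho>\sigma^{-1}$ and $\theta<\sigma^{-4(m+1)}$. Choose a smooth radial approximation $0\le\phi\le M_1$ whose mass $\varrho$ and temperature $\theta$ still satisfy these inequalities. Put $b=\sqrt\theta$, and take $e^{2c_0}<\varrho\sigma$. Since $b^{-2}\phi(v/b)\le M_\theta$, it suffices to show that $\mathsf F$ is bounded and tends uniformly to $\varrho M_\theta$.

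We recall the Fourier argument, cf.\ \cite{CGT}. By Bobylev's identity, $\psi(t,|\xi|)=\varrho^{-1}\hat{\mathsf F}(t/\varrho,\xi)$ solves
\[
\partial_t\psi+\psi=\int_0^{2\pi}\psi(t,r|\cos\vartheta|)\,\psi(t,r|\sin\vartheta|)\,\frac{d\vartheta}{2\pi}.
\]
For small $c$ and large $C$, the bounds
\[
|\psi|\le(1+cr^2)^{-2},\qquad|\psi-e^{-\theta r^2/2}|\le Ce^{-t/4}r^4
\]
hold at $t=0$. Picard iteration of the Duhamel formula preserves them, because $(1+cr^2\cos^2\vartheta)(1+cr^2\sin^2\vartheta)\ge1+cr^2$ and $\cos^4+\sin^4$ has mean $\frac34$. Fourier inversion and dominated convergence finish the proof.
\end{proof}

\subsection{A localized cloud.}
Let $\ell=\sigma b<1$. If $f$ solves \eqref{B}, then so does $\ell b\,f(\tau+\sigma t,\ell x,bv)$. Its profile at time $t$ is $\cR f^\#(\tau+\sigma t)$, where
\[
\cR F(x,v)=\ell b\,F(\ell x-\tau bv,\,bv).
\]
This symmetry preserves $L^2$ norms and optical depths.

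Fix $\chi\in C_c^\infty(\{|x|<1\})$ with $0\le\chi\le1$ and $\chi=1$ for $|x|\le\ell$. Put
\[
\Phi(x,v)=\chi(x/L)\phi(v),\qquad
\Psi=\cR^{-1}\Phi=\sigma^{-1}b^{-2}\chi\Big(\frac{x+\tau v}{\ell L}\Big)\phi(v/b).
\]
We surround the cloud by an absorbing wall. Let $a_0=\Lambda\chi_1(t)\chi_2(q)$, where $\chi_1,\chi_2$ are smooth with values in $[0,1]$. We take $\chi_1\in C_c^\infty(0,\tau)$ equal to $1$ on $[\frac\tau4,\frac{3\tau}4]$, and $\chi_2$ equal to $0$ for $|q|\le L$ and to $1$ for $|q|\ge2L$. Then $\lambda_0=\cB a_0$ vanishes for $|x|\le L$, and $\lambda_0\ge\frac23\Lambda\chi_1$ for $|x|\ge4L$.

\begin{lemma}\label{ref}
There are $L,c_1>0$ such that for every $\Lambda\ge0$ the problem $\D g+\lambda_0g=Q(g,g)$, $g(0)=\Phi$, is solvable on $[0,\tau]$, with
\[
|g^\#|+|\partial_tg^\#|\le E:=C_\Lambda\jb z^{-4},\qquad
g^\#(\tau)\ge e^{2c_0}\Psi+2c_1\ \text{ on }\supp\Psi .
\]
\end{lemma}

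\begin{proof}
Use the norm $\|u\|_Y=\|\sup_x\jb{(x/L,v)}^4|u|\|_{L^1_v\cap L^\infty_v}$. By \eqref{sup} and conservation of energy, both parts of $Q$ are bounded bilinear maps on $Y$. Damped transport is bounded on $Y$ up to time $\tau$. These bounds are uniform in $L\ge1$ and $\Lambda\ge0$. Placing the weight on one factor at a time, Gronwall's inequality bounds $\jb v^5\mathsf F$ and $\jb v^5\partial_t\mathsf F$ in $L^1_v\cap L^\infty_v$ on $[0,\tau]$.

The function $g^0=\chi(x/L)\mathsf F(\chi(x/L)t,v)$ satisfies $\partial_tg^0=Q(g^0,g^0)$, $\lambda_0g^0=0$ and $\|v\cdot\nabla_xg^0\|_Y\le C/L$. For large $L$, Picard iteration and Gronwall's inequality give $g$ on $[0,\tau]$ with $\|g-g^0\|_Y\le C/L$. Finally $(g^0)^\#(\tau)=\mathsf F(\tau)$ on $\supp\Psi$, so Lemma \ref{hom} applies.
\end{proof}

\subsection{Norms.}
Choose a ball $Z\supset\supp\Psi$ so large that, for $z\notin Z$, we have $|x+tv|\ge4L$ on at least half of $[\frac\tau4,\frac{3\tau}4]$. Then
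\begin{equation}\label{wall}
X_{[0,3\tau/4]}\lambda_0\ge\Lambda\tau/6\qquad\text{outside }Z .
\end{equation}
Let $\gamma=\frac1{50}$, and put
\[
\varpi=1+\kappa|z|^\gamma,\qquad\|F\|_*=\|\varpi F\|_2+\kappa\|F\|_{4/3}.
\]
Define $\varpi'$ by $\varpi\cR F=\cR(\varpi'F)$. Fix $\kappa>0$ so small that
\begin{equation}\label{iso}
\varpi'\le e^{c_0/4}\text{ on }Z,\qquad\|\cR F\|_*\le e^{c_0/4}\|F\|_2\ \text{ if }\supp F\subset Z .
\end{equation}
Take $C_1\ge1$ with $\varpi'\le C_1\varpi$ and $\|\cR F\|_*\le C_1\|F\|_*$ for all $F$. Then fix $\Lambda$ so that
\begin{equation}\label{Lam}
C_1e^{1-\Lambda\tau/6}\le c_0/10 .
\end{equation}
This fixes $g$ and $E$. For $I\subset[0,\tau]$ we have
\begin{equation}\label{star}
\|\Gamma_I(F,G)\|_*\le C\|F\|_2\|G\|_*,\qquad
\|\Gamma_I(F,E)\|_*+\|E\,\N_IF\|_*\le\Theta(|I|)\|F\|_*,
\end{equation}
where $\Theta(0+)=0$. The first bound follows from Lemma \ref{bil} and \eqref{NGw}. For $\Gamma_I(F,E)$, use $[E]_{p,I}\to0$ and interpolate with \eqref{NGw} at exponent $2\gamma$. For the last term, use \eqref{xray} and $\|X_I\mu\|_{L^\infty_vL^2_x}\le|I|^{1/2}\|\mu\|_{L^2_{t,x}}$.

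\subsection{The cooling step.}
Below, $h$ is the cloud and $r$ is the rest of the gas. The parameter $\xi$ adjusts the filter to the state of the cloud.

\begin{proposition}\label{step}
There exist
\begin{itemize}
\item numbers $0<\eps<\delta<\min(1,\|\Phi\|_2/4)$, $\tau'\in(\frac{3\tau}4,\tau)$ and $C_2,C_3$;
\item a closed ball $K$ about $0$ in a finite-dimensional space, and a continuous map $\pi:L^2\to K$;
\item a finite sum $a_\xi=\sum_ip_i(\xi)a^i$, with $p_i\ge0$ continuous on $K$ and $a^i\in\mathcal A((\tau',\tau))$,
\end{itemize}
with the following property. Call $H\ge0$ \emph{good} if $\|H-\Phi\|_*\le\delta$ and $\|\N(\varpi H)\|_\infty\le C_3$. Then $\Phi$ is good. Let $\xi\in K$, $B\ge1/\eps$ and $T\le\tau$. Let $f=h+r$ be a solution on $[0,T]$ such that $h,r\ge0$, $h(0)$ is good, $\|h^*\|_*<\infty$, and
\begin{equation}\label{hyp}
\begin{gathered}
\D h+\rho_fh=Q^+(h+2r,h),\qquad\|r^*\|_2\le\eps,\\
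X_{[0,T]}|\rho_r-\lambda_0-\cB a_\xi|\le\eps\quad\text{for }|z|\le B .
\end{gathered}
\end{equation}
\begin{enumerate}
\item[(i)] Then $\|h^*\|_*\le C_2$.
\item[(ii)] If $T=\tau$ and $\xi=\pi(f^\#(\tau'))$, then $\cR(\one_{|z|\le B}h^\#(\tau))$ is good. The remainder $\Delta=\one_{|z|>B}h^\#(\tau)$ satisfies $\|\Delta\|_2+\|\N\Delta\|_\infty\le CB^{-\gamma}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will take $\delta$ small. First fix $\eps$ and $\tau'$ as functions of $\delta$, so that
\[
\eps+\|E\one_{|z|>1/\eps}\|_*+(\tau-\tau')+\Theta(\tau-\tau')\le\delta^2 .
\]
For small $\delta$ we have $Z\subset\{|z|\le B\}$, and $\lambda_0=0$ on $I'=[\tau',\tau]$. We write $O(\delta^2)$ for a function whose norm $\|\cdot\|_*$ is at most $C\delta^2$, with $C$ independent of $\delta$. Steps 1--3 do not depend on the choice of $a_\xi$ or $C_3$.

\emph{Step 1: Stability up to time $\tau'$.} The difference $w=h-g$ solves
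\[
\D w+\rho_fw=\cL w+Q^+(w,w)+2Q^+(r,h)-(\rho_r-\lambda_0)g,\qquad\cL w=2Q^+(w,g)-g\rho_w .
\]
Let $W=w^*_{\min(T,\tau')}$. In Duhamel's formula with damping $\rho_f$, the last source term contributes at most $\eps E$ for $|z|\le B$. Elsewhere it contributes at most $(1+\Lambda\tau)E$, because $\rho_r\le\rho_f$. So it is $O(\delta^2)$. By \eqref{star}, the two preceding terms contribute at most $C\|W\|_*^2+C\delta^2(1+\|W\|_*)$. On an interval $I$, the term $\cL w$ contributes at most $2\Theta(|I|)\|W\|_*$.

The norm $\|w_t^*\|_*$ is continuous in $t$, by dominated convergence. A continuity argument on a fixed number of subintervals therefore gives $\|W\|_*\le C\delta$. If $T\ge\tau'$, it also gives
\begin{equation}\label{exp}
h^\#(\tau')=g^\#(\tau)+e^{-\nu(\tau')}w(0)+w_1+O(\delta^2),\qquad
w_1=\int_0^{\tau'}e^{\nu(s)-\nu(\tau')}(\cL w)^\#\,ds .
\end{equation}

\emph{Step 2: The interval $I'$.} If $T>\tau'$, let $P'=\int_{\tau'}^TQ^+(h+2r,h)^\#$. Then $h^*\le E+W+P'$, and \eqref{star} gives
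\[
\|P'\|_*\le C\delta^2(1+\|P'\|_*)+C(\delta+\|P'\|_*)^2 .
\]
By continuity in $T$, $P'=O(\delta^2)$. This proves (i) with $C_2=\|E\|_*+1$. If $T=\tau$, then
\begin{equation}\label{last}
h^\#(\tau)=e^{-\nu'}h^\#(\tau')+O(\delta^2),\qquad\nu'=X_{I'}\rho_f .
\end{equation}

\emph{Step 3: Compactness.} Consider any sequence of solutions as in Step 1, with $T\ge\tau'$ and $\delta\to0$. We claim that $w_1/\delta$ is precompact for $\|\cdot\|_*$.

Put $u=w/\delta$ and $U=W/\delta$. Then $|w_1|/\delta\le2\Gamma_{[0,\tau]}(U,E)+E\N U$. This majorant is bounded in $L^{5/2}$, by Lemma \ref{bil} and \eqref{xray}. Its restriction to $|z|>2R$ tends uniformly to zero in $\|\cdot\|_*$ as $R\to\infty$. For the second term this holds because $\N U$ is bounded in $L^4$. For the first, \eqref{labels} lets us restrict $U$ or $E$ to $|z|>R$; then use \eqref{star} and $\|U\one_{|z|>R}\|_2\le CR^{-\gamma}$. So it suffices to prove precompactness in $L^1_{\rm loc}$.

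By Step 1 and \eqref{duh}, $u$ is bounded in $L^2_{\rm loc}$ and $\D u$ in $L^1_{\rm loc}$, so (C) applies. By \eqref{carl}, $\cL u(v)=\int k(t,x,v,v_1)u(v_1)\,dv_1$ for a fixed kernel with $|k|\le C(1+|v-v_1|^{-1})$. Let $(t,x)$ range over a compact set $\Sigma$, and let $v$ be bounded. The region $|v-v_1|<1/R$ contributes $O(1/R)$ in $L^1$. For large $R$, the region $|v_1|>R$ contributes at most $C\|U\|_{4/3}\|\one_{|v|>R}X\one_\Sigma\|_4$, which tends to zero. The remaining kernel can be approximated in $L^2$ by finite sums of smooth products $\psi_1(t,x,v)\psi_2(v_1)$. Hence $\cL u$ is precompact in $L^1_{\rm loc}((0,\tau)\times\R^4)$.

Times near $0$ and $\tau$ contribute little, by \eqref{star}. The exponential in \eqref{exp} is at most $1$. It converges locally in measure, because $X_{[0,\tau']}|\rho_f-\rho_g-\lambda_0|\le\N W+\eps$ for $|z|\le B$. The claim follows.

Let $\kappa_1=c_0/(20C_1)$. There is a finite-dimensional space $V$ of bounded, compactly supported functions such that, for all small $\delta$, every possible $w_1$ is within $\kappa_1\delta$ of $V$. Otherwise, an increasing sequence of such spaces with dense union would produce a sequence contradicting the claim. Thus \eqref{exp} becomes
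\begin{equation}\label{exp2}
h^\#(\tau')=g^\#(\tau)+y+e^{-\nu(\tau')}w(0)+\zeta,\qquad
y\in V,\quad\|y\|_*\le C\delta,\quad\|\zeta\|_*\le2\kappa_1\delta .
\end{equation}

\emph{Step 4: Choice of the filter.} Let $\Pi$ be restriction to $Z$ followed by the orthogonal projection of $L^2(Z)$ onto $V|_Z$. By Step 1, $\Pi(f^\#(\tau')-g^\#(\tau))$ always lies in the ball $K\subset V|_Z$ of radius $C\delta$. Let $\pi(F)$ be the point of $K$ nearest to $\Pi(F-g^\#(\tau))$. As $V$ is fixed, for small $\delta$ we have $|y|,|\xi|\le\min(E,c_1)$ for all $\xi\in K$ and all $y$ in \eqref{exp2}.

Define $\mu_\xi=\Psi/(g^\#(\tau)+\xi)$ on $\supp\Psi$, and $\mu_\xi=0$ elsewhere. By Lemma \ref{ref}, $0\le\mu_\xi\le e^{-2c_0}$. We choose $a_\xi$ so that
\begin{equation}\label{axi}
X\cB a_\xi\ge c_0\ \text{ on }Z,\qquad(e^{-X\cB a_\xi}-\mu_\xi)E=O(\delta^2).
\end{equation}
To do so, first take $a^0\in\mathcal A((\tau',\tau))$ with $X\cB a^0=c_0$ on $Z$; a function of $t$ times a wide cutoff in $q$ will do. The functions $\psi_\xi=-\log(\mu_\xi+\delta^2)-c_0$ are non-negative and depend continuously on $\xi$ in $L^\infty$. Choose a finite partition of unity $p_i$ on $K$ and points $\xi^i$ with $|\psi_\xi-\sum_ip_i(\xi)\psi_{\xi^i}|\le\delta^2$. By Proposition \ref{filter} and dominated convergence, there are $a^i\in\mathcal A((\tau',\tau))$ with
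\[
\Big\|E\min\Big(1,\sum_i|X\cB a^i-\psi_{\xi^i}|\Big)\Big\|_*\le\delta^2 .
\]
Then $a_\xi=a^0+\sum_ip_i(\xi)a^i$ satisfies \eqref{axi}.

\emph{Step 5: Proof of (ii).} We work on $\{|z|\le B\}$. There $|\nu'-X\cB a_\xi|\le\eps+\N_{I'}h^*$. So \eqref{star} and \eqref{axi} give $(e^{-\nu'}-\mu_\xi)E=O(\delta^2)$. Also $\nu'\ge c_0-\eps$ on $Z$, and $\nu(\tau')\ge\Lambda\tau/6-\eps$ outside $Z$ by \eqref{wall}.

Since $\xi=\Pi(f^\#(\tau')-g^\#(\tau))$, \eqref{exp2} shows that $h^\#(\tau')=g^\#(\tau)+\xi+\zeta'$ on $Z$, where
\[
\zeta'=(1-\Pi)\big(e^{-\nu(\tau')}w(0)+\zeta\big)-\Pi r^\#(\tau'),\qquad
\|\zeta'\|_{L^2(Z)}\le(1+2\kappa_1)\delta+\eps .
\]
Outside $Z$ we use \eqref{exp2} and $\mu_\xi=0$. Then \eqref{last} yields
\[
h^\#(\tau)-\Psi=e^{-\nu'}\zeta'\one_Z+e^{-\nu'}\big(e^{-\nu(\tau')}w(0)+\zeta\big)\one_{Z^c}+O(\delta^2).
\]
Apply $\cR$, and use \eqref{iso}, \eqref{Lam} and $e^{-3c_0/4}\le1-c_0/2$:
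\[
\begin{aligned}
\|\cR(\one_{|z|\le B}h^\#(\tau))-\Phi\|_*
&\le\Big(e^{-3c_0/4}(1+2\kappa_1)+\frac{c_0}{10}+2C_1\kappa_1\Big)\delta+C\delta^2\\
&\le\Big(1-\frac{c_0}5\Big)\delta+C\delta^2 .
\end{aligned}
\]
This is at most $\delta$ for small $\delta$, which we now fix.

Finally, on all of $\R^4$ we have $h^\#(\tau)\le e^{-\nu(\tau)}h(0)+P$, where $P=\Gamma_{[0,\tau]}(h^*+2r^*,h^*)$. By (i) and \eqref{NGw}, $\|\N(\varpi P)\|_\infty\le C$. The lower bounds for $\nu$ above give $\varpi'e^{-\nu(\tau)}\le e^{-c_0/2}\varpi$ for $|z|\le B$. Hence
\[
\|\N(\varpi\cR(\one_{|z|\le B}h^\#(\tau)))\|_\infty\le e^{-c_0/2}C_3+C\le C_3
\]
if $C_3$ is large. We also take $C_3$ large enough for $\Phi$ to be good. The bounds on $\Delta$ follow from $\Delta\le CB^{-\gamma}\varpi\,(h(0)+P)$.
\end{proof}

\section{Proof of the blow-up theorem}

We now place the beams for infinitely many cooling steps in one initial datum. Everything from the previous section is fixed. The only free parameter is a large speed $N_0$, and $o(1)$ means a quantity that tends to zero as $N_0\to\infty$, uniformly in all other choices.

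\subsection{The initial data.}
Let $t_0=0$, $t_{k+1}=t_k+\sigma^k\tau$ and $t_k'=t_k+\sigma^k\tau'$. By \emph{frame $k$} we mean the variables obtained by applying the symmetry $\cR$ exactly $k$ times. There $[t_k,t_{k+1}]$ becomes $[0,\tau]$. Put $N_k=N_0b^{-k}$ and $B_k=N_k^{1/8}$. Fix $0\le\chi_3\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $\boldsymbol\xi=(\xi_k)_{k\ge0}\in K^{\mathbb N}$, define
\[
A_k=A_{N_k}\big[a_0\,\chi_3(q/B_k^2)+a_{\xi_k}\big],\qquad
A=\sum_{k\ge0}\cR^{-k}A_k,\qquad f_0=\Phi+A .
\]
All particles of $A$ have speed between $N_0$ and $2N_0$. Lemma \ref{beams} gives
\begin{equation}\label{small}
\|A\|_2\le C\sum_kN_k^{-3/8}=o(1),\qquad\sup_{|v|\ge N_0}\N f_0=o(1).
\end{equation}
For the contribution of $\Phi$ we used $\rho[\Phi]\le C\jb t^{-2}\one_{|x|\le C\jb t}$.

With constants that may depend on $N_0$, the function $\cR^{-k}A_k$ is bounded by $C\sigma^{-k}$, is supported in $N_0t_k\le|x|\le C\sigma^k$, and has mass at most
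\[
C(\ell b)^kN_kB_k^2\le C(\sigma b^{3/4})^k .
\]
Since $\sigma^{m+1}b^{3/4}<1$, the datum $f_0$ is smooth and bounded, and $\jb z^mf_0\in L^1$. It depends continuously on $\boldsymbol\xi$, from the product topology to $L^1\cap L^2$. Theorem \ref{main} and Lemma \ref{prop} apply to it.

We also check \eqref{old}. Let $\frac12<\alpha\le1$. The $q$-derivative of the profile of $A_k$ is bounded in $L^1_q\cap L^2_q$, so the profile is bounded in $\dot H^\alpha_q$, uniformly in $k$. A derivative of order $\alpha$ in the direction of $v$ gains a factor $N_k^{-\alpha}\le B_k^{-1}$. Hence $\||\nabla_x|^\alpha A_k\|_2\le CN_k^{-1/2}$, and
\[
\||\nabla_x|^\alpha\cR^{-k}A_k\|_2\le C(\sigma^{-1/2}\ell^{1/2-\alpha})^k .
\]
This is summable when $\alpha$ is close to $\frac12$.

\subsection{Choice of the parameters.}
Later beams slightly influence earlier steps, so we choose all the $\xi_k$ at once. Let $M_k=(k+1)(C_2+1)$. Let $\chi_4:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If $f$ is the maximal solution for $\boldsymbol\xi$, put
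\[
\Xi_k(\boldsymbol\xi)=\chi_4\big(\|f^*_{t_k'}\|_2/M_k\big)\,\pi\big(\cR^kf^\#(t_k')\big)\quad\text{if }T_{\max}>t_k',
\]
and $\Xi_k(\boldsymbol\xi)=0$ otherwise.

The map $\Xi_k$ is continuous where $T_{\max}>t_k'$, by Theorem \ref{main}(iii). If $T_{\max}\le t_k'$, then $\|f_T^*\|_2>2M_k$ for some $T<T_{\max}$. This persists nearby, so $\Xi_k$ vanishes in a neighborhood. By the Schauder--Tychonoff theorem, $\Xi=(\Xi_k)$ has a fixed point in the compact convex set $K^{\mathbb N}$. From now on $f$ is the corresponding solution.

\subsection{The induction.}
We split $f=h+r$, starting from $h(0)=\Phi$ and $r(0)=A$. On $[t_k,t_{k+1}]$, as long as $f$ exists, let $r$ be the minimal non-negative solution of
\[
\D r+\rho_fr=Q^+(r,r)
\]
with the given value at $t_k$. It is obtained by monotone iteration, and $r\le f$. Then $h=f-r\ge0$ satisfies the equation in \eqref{hyp}. At time $t_{k+1}$ we transfer from $h^\#$ to $r^\#$ the part $\Delta_k$ which lies in $\{|z|>B_k\}$ in frame $k$.

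We claim that if $N_0$ is large, then for each $k$ we have $T_{\max}>t_{k+1}$, and both parts of Proposition \ref{step} apply in frame $k$, with $\xi=\xi_k$ and $B=B_k$. Assume this for all $j<k$. Then $\cR^kh^\#(t_k)$ is good, and
\[
\sum_{j<k}\big(\|\Delta_j\|_2+\|\N\Delta_j\|_\infty\big)\le C\sum_jB_j^{-\gamma}=o(1).
\]
Let $t_k\le T\le t_{k+1}$, with $T<T_{\max}$.

\emph{The rest of the gas.} Let $G$ be the barrier of $A+\sum_{j<k}\Delta_j$ on $[0,\infty)$. By induction over the intervals and the monotone iterates, $r^\#(t)\le A+\sum_{t_{j+1}\le t}\Delta_j+\Gamma_{[0,t]}(G,G)\le G$, where the sum includes only $j<k$. So Duhamel's formula and \eqref{NG} give
\begin{equation}\label{rest}
\|r^*\|_2=o(1),\qquad0\le r^\#-e^{-\nu}A\le d:=\sum_{j<k}\Delta_j+\Gamma(G,G),\qquad\|\N d\|_\infty=o(1).
\end{equation}

\emph{The beams survive.} Suppose for the moment that $\|h^*\|_*\le2C_2$ in frame $k$, up to time $T$. For $j\le k$ let $P_j=\Gamma_{[0,\tau]}(h^*+2r^*,h^*)$, computed in frame $j$ from the suprema over step $j$. Then
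\[
f^\#\le f_0+\Gamma(G,G)+\sum_{j\le k}\cR^{-j}P_j .
\]
A speed $|v|\ge N_0$ is at least $N_j$ in frame $j$, where \eqref{NGw} gives $\N P_j\le CN_j^{-\gamma}$. Together with \eqref{small} and \eqref{NG}, this shows that
\begin{equation}\label{surv}
\nu(T)=o(1)\qquad\text{uniformly for }|v|\ge N_0 .
\end{equation}

\emph{The absorption is correct.} Work in frame $k$, with $0\le t\le\tau$. Trajectories with $|z|\le B_k$ stay in $\{|x|\le B_k^2\}$. The profiles of all beams are supported in a fixed compact subinterval of $(0,\tau)$. So every beam with $j\ne k$ is at distance at least $cN_k>B_k^2$ from the origin. By \eqref{beam}, $\rho[A_k]=\lambda_0+\cB a_{\xi_k}+O(B_k^2/N_k)$ for $|x|\le B_k^2$. With \eqref{rest} and \eqref{surv}, this proves \eqref{hyp} for large $N_0$.

\emph{Closing the induction.} Proposition \ref{step}(i) now improves our provisional bound from $2C_2$ to $C_2$. By Lemma \ref{prop}, $\|h^*\|_*$ is finite and continuous in $T$. So the bound holds for all $T$ under consideration, and $\|f_T^*\|_2\le M_k$. Theorem \ref{main}(i) gives $T_{\max}>t_{k+1}$. The cutoff in $\Xi_k$ equals $1$, so the fixed point equation reads $\xi_k=\pi(\cR^kf^\#(t_k'))$. Thus Proposition \ref{step}(ii) applies, and the claim is proved.

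\subsection{Conclusion.}
The solution $f$ is global, and by Lemma \ref{prop} it is bounded on bounded time intervals. Moreover,
\[
\sup_t\|f(t)\|_2\le C_2+1,\qquad\|\cR^kf^\#(t_k)-\Phi\|_2\le\delta+\eps\le\tfrac12\|\Phi\|_2 .
\]
So $f^\#(t_k)$ has $L^2$ norm at least $\frac12\|\Phi\|_2$ on a set of measure $(\ell b)^{2k}|\supp\Phi|$, which tends to zero. Hence $f^\#(t_k)$ has no limit in $L^2$, and $\|f(t_k)\|_p\to\infty$ for every $p>2$. This proves Theorem \ref{blow}(ii).

For part (i) we use the projective symmetry of \eqref{B}; see \cite{BI}. For $0\le s<1$ put
\[
\tilde f(s,x,v)=f\Big(\frac s{1-s},\ \frac x{1-s},\ (1-s)v+x\Big).
\]
With $t=s/(1-s)$ we have $\tilde f^\#(s,x,v)=f^\#(t,x,x+v)$. The change of velocity multiplies the collision integral by $(1-s)^{-2}=dt/ds$. So $\tilde f$ is a solution on $[0,1)$ with datum $f_0(x,x+v)$. This datum is smooth and bounded, and has a finite moment of order $m$. In particular it lies in $L^1\cap L^2$, so $\tilde f$ is the solution given by Theorem \ref{main}.

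The map $(x,v)\mapsto(x,x+v)$ preserves measure. Therefore the properties of $f$ as $t\to\infty$ become the asserted properties of $\tilde f$ as $s\to1$. Since $\tilde f(s)$ has no limit in $L^2$, we have $T_{\max}=1$. \qed

\end{document}
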